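\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\DeclareMathOperator\Prob{Prob}
\DeclareMathOperator\Ord{Ord}
\DeclareMathOperator\Fix{Fix}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diam{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{lau}{Lau's problem}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Amenability and nonexpansive actions on convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an amenable group acting by isometries, not necessarily affine, on a bounded convex subset of a normed space. We prove that the action has almost fixed points. It follows that every action of $G$ by weak$^*$ continuous nonexpansive maps on a weak$^*$ compact convex set has a fixed point. This answers a question of Lau for all discrete groups, and we extend the answer to a class of left amenable semigroups containing the left cancellative ones. The proof combines almost invariant weights on an ordered set with a card shuffling argument, which removes the need for an invariant order.
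\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Day \cite{Day}, a semigroup is left amenable if and only if it fixes a point whenever it acts by continuous affine maps on a non-empty compact convex subset of a locally convex space. The word ``affine'' cannot simply be erased: the infinite dihedral group acts on the interval $[-\infty,+\infty]$ without fixed points. A classical theme of metric fixed point theory is to replace it by \emph{nonexpansive}, that is, $1$-Lipschitz. The following question goes back to Lau \cite{Lau76,Lau91}; see also \cite{LZ}.

\begin{lau}
Let $S$ be a left amenable semigroup acting on a non-empty weak$^*$ compact convex subset of a dual Banach space, by maps which are weak$^*$ continuous and nonexpansive for the norm. Must $S$ have a fixed point?
\end{lau}

We show that the answer is yes when $S$ is a group. The main step requires no compactness. An action of a group $G$ on a metric space $(X,d)$ has \emph{almost fixed points} if, for every finite set $E\subset G$ and every $\varepsilon>0$, some $x\in X$ satisfies $d(gx,x)<\varepsilon$ for all $g\in E$.

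\begin{thm}\label{t-main}
Let $G$ be an amenable group, and let $K$ be a non-empty bounded convex subset of a normed space. Then every action of $G$ by isometries of $K$ has almost fixed points.
\end{thm}

The isometries are only defined on $K$, and need not be affine. There may be no true fixed point, as the action of $\Z$ on the probability vectors in $\ell^1(\Z)$ shows. Under the hypotheses of Lau's problem there is one, and we obtain two nonlinear characterisations of amenability.

\begin{cor}\label{c-main}
The following properties of a group $G$ are equivalent.
\begin{enumerate}
\item\label{i-1} $G$ is amenable.
\item\label{i-2} Every isometric action of $G$ on a non-empty bounded convex subset of a normed space has almost fixed points.
\item\label{i-3} Every action of $G$ by weak$^*$ continuous nonexpansive maps on a non-empty weak$^*$ compact convex subset of a dual Banach space has a fixed point.
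\end{enumerate}
\end{cor}

Theorem \ref{t-main} follows from a statement about arbitrary groups, acting on metric spaces with a weak form of convexity: the orbit map extends to an equivariant Lipschitz map defined on probability measures (Theorem \ref{t-precise}). This generality also lets us treat semigroups $S$ which satisfy \emph{Klawe's condition}:
\begin{equation}\label{e-klawe}\tag{K}
\text{if } a,b,s\in S \text{ and } sa=sb, \text{ then } at=bt \text{ for some } t\in S.
\end{equation}
It holds for left cancellative semigroups, for commutative ones, and for finite left amenable ones (Remark \ref{r-klawe}).

\begin{thm}\label{t-semigroup}
Let $S$ be a left amenable semigroup satisfying \eqref{e-klawe}. Suppose that $S$ acts by weak$^*$ continuous nonexpansive maps on a non-empty weak$^*$ compact convex subset $K$ of a dual Banach space. Then the set of common fixed points is non-empty, and it is the image of a nonexpansive retraction of $K$.
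\end{thm}

All groups and semigroups in this paper are discrete. Lau also asked his question for jointly continuous actions of amenable semitopological semigroups. We do not settle that version, nor the case of discrete semigroups violating \eqref{e-klawe}.

\subsection*{Context and previous work}
One group of earlier results restricts the convex set. When it is compact in norm, fixed points were found by DeMarr \cite{DeMarr} for commutative semigroups and by Takahashi \cite{Takahashi} for left amenable ones. Lau and Takahashi \cite{LT} solved Lau's problem for norm separable sets. Wi\'snicki \cite{Wisnicki} proved a nonlinear Ryll-Nardzewski theorem, which applies to groups acting on subsets of dual spaces with the Radon--Nikod\'ym property. Such hypotheses exclude the basic example of a weak$^*$ compact set, the unit ball of $\ell^\infty$.

A second group of results allows any convex set and restricts the semigroup. Borzdy\'nski and Wi\'snicki \cite{BW} solved the commutative case. The closest work to ours is the recent preprint of Borzdy\'nski \cite{Borzdynski}, which treats elementary amenable groups and finite left amenable semigroups. Theorem \ref{t-semigroup} covers these classes. It also covers groups of intermediate growth and infinite finitely generated simple amenable groups, which are not elementary amenable \cite{Chou}. For actions with no metric assumption, see Monod, Tamuz and Teryoshin \cite{MTT}.

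A related construction appears in one-dimensional dynamics. Kim, Matte Bon, de la Salle and Triestino \cite{KMST} realise order-preserving actions of groups of subexponential growth by $C^1$ diffeomorphisms. They choose a summable weight $\nu$ which is nearly invariant, blow up each point $g$ to an interval of length $\nu(g)$, and fill in the intervals using an equivariant family of maps. The resulting estimates involve only the weight, however complicated the order is. Section \ref{s-order} takes up the idea of a nearly invariant weight, in a construction which resembles this scheme. Our equivariant family consists of the translates of the convex structure of $K$, and the interval attached to $g$ is a period of time, during which a point is dragged along the segments of the $g$-th structure. This already proves Theorem \ref{t-main} for left-orderable groups.

The main new ingredient, in Section \ref{s-shuffle}, dispenses with the invariant order. We use the translated convex structures to shuffle the order, in such a way that any two orders eventually behave as if they were the same. The shuffle is the inverse riffle shuffle of Gilbert, Shannon and Reeds, see \cite{AD}. Producing a symmetric mean by iterating non-symmetric ones is also the principle behind the barycentres of Es-Sahib and Heinich \cite{EH} and Navas \cite{Navas}. Those barycentres, like the ones used by Basso \cite{Basso}, are equivariant under isometries which preserve the chosen geodesics, and this is the assumption that we must do without. Finally, Section \ref{s-semigroup} passes from groups to semigroups by a version of the classical natural extension.

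\section{Almost invariant weights along an order}\label{s-order}

We work with the following notion of convexity, in the terminology of Descombes and Lang \cite{DL}.

\begin{defn}
A \emph{conical bicombing} on a metric space $(X,d)$ assigns to $x,y\in X$ and $t\in[0,1]$ a point $[x,y]_t\in X$, in such a way that:
\begin{enumerate}[label=(B\arabic*)]
\item\label{b1} $[x,y]_0=x$, $[x,y]_1=y$, and $d([x,y]_t,[x,y]_{t'})\le |t-t'|\,d(x,y)$;
\item\label{b2} $d([x,y]_t,[x',y']_t)\le (1-t)\,d(x,x')+t\,d(y,y')$.
\end{enumerate}
\end{defn}

On a convex subset of a normed space one can take $[x,y]_t=(1-t)x+ty$. In general \ref{b1} gives $[z,z]_t=z$, so that \ref{b2} implies
\begin{equation}\label{e-convex}
d([x,y]_t,z)\le (1-t)\,d(x,z)+t\,d(y,z).
\end{equation}

Until the end of the proof of Theorem \ref{t-precise}, we fix a complete metric space $X$ of finite diameter $D$, a conical bicombing on $X$, a point $o\in X$, and an isometric action of an arbitrary group $G$ on $X$. The action need not preserve the bicombing. Instead, each $g\in G$ defines its own conical bicombing
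\[
[x,y]^g_t:=g\,[g^{-1}x,g^{-1}y]_t,
\]
and these form an equivariant family:
\begin{equation}\label{e-family}
h\,[x,y]^g_t=[hx,hy]^{hg}_t\qquad\text{for all } g,h\in G.
\end{equation}
Note that \ref{b2} compares two segments only if they have the same superscript, whereas \eqref{e-convex} is available for every superscript and every point $z$.

Let $\Prob(G)$ be the set of non-negative functions of norm one in $\ell^1(G)$, with the action $(h\nu)(g)=\nu(h^{-1}g)$. Let $\Prob_f(G)$ be the dense subset of finitely supported functions. For a finite set $F\subset G$, we denote by $\Ord(F)$ the set of lists $w=(g_1,\dots,g_n)$ which enumerate $F$ without repetition. We write $hw=(hg_1,\dots,hg_n)\in\Ord(hF)$. Two lists $w\in\Ord(F)$ and $w'\in\Ord(F')$ \emph{agree on} a set $C\subseteq F\cap F'$ if the elements of $C$ occur in the same order in both.

\begin{prop}\label{p-order}
There are maps $\Phi_\nu\colon\Ord(\supp\nu)\to X$, indexed by $\nu\in\Prob_f(G)$, with the following properties.
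\begin{enumerate}[label=(\roman*)]
\item\label{p-i} We have $\Phi_{h\nu}(hw)=h\,\Phi_\nu(w)$ for every $h\in G$, and the only value of $\Phi_{\delta_g}$ is $go$.
\item\label{p-ii} If $w\in\Ord(\supp\nu)$ and $w'\in\Ord(\supp\nu')$ agree on $\supp\nu\cap\supp\nu'$, then
\[
d(\Phi_\nu(w),\Phi_{\nu'}(w'))\le 2D\,\|\nu-\nu'\|_1.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $g\in G$ and $a\ge0$, define $A^g_a\colon X\to X$ by
\[
A^g_a(x)=[x,go]^g_{1-e^{-a}}.
\]
We think of this map as dragging $x$ towards $go$ for a time $a$. The map $A^g_0$ is the identity, and $hA^g_ah^{-1}=A^{hg}_a$ by \eqref{e-family}. Since $|e^{-a}-e^{-a'}|\le|a-a'|$, conditions \ref{b2} and \ref{b1} give
\begin{equation}\label{e-step}
d(A^g_a(x),A^g_{a'}(x'))\le e^{-a}d(x,x')+D\,|a-a'|.
\end{equation}
For $w=(g_1,\dots,g_n)\in\Ord(\supp\nu)$, set
\[
A_{\nu,w}=A^{g_1}_{\nu(g_1)}\circ\dots\circ A^{g_n}_{\nu(g_n)}.
\]
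This map is $e^{-1}$-Lipschitz, and we let $\Phi_\nu(w)$ be its unique fixed point. Property \ref{p-i} follows from uniqueness.

Let $w,w'$ be as in \ref{p-ii}. Their common entries cut each of them into the same number of possibly empty blocks. By concatenating corresponding blocks, we obtain an enumeration $v$ of $\supp\nu\cup\supp\nu'$ which contains both $w$ and $w'$ as subsequences. As $A^g_0$ is the identity, both $A_{\nu,w}$ and $A_{\nu',w'}$ can be written as compositions indexed by $v$. Applying \eqref{e-step} once for each entry of $v$, we find
\[
d(A_{\nu,w}(x),A_{\nu',w'}(x'))\le e^{-1}d(x,x')+D\,\|\nu-\nu'\|_1.
\]
Take $x=\Phi_\nu(w)$ and $x'=\Phi_{\nu'}(w')$. Since $1-e^{-1}>1/2$, we get \ref{p-ii}.
\end{proof}

\begin{exmp}\label{e-orderable}
Suppose that $G$ has a left-invariant linear order, and let $w_\nu$ be the increasing enumeration of $\supp\nu$. Any two such lists agree on their common entries, and $hw_\nu=w_{h\nu}$. Hence $\nu\mapsto\Phi_\nu(w_\nu)$ extends to an equivariant $2D$-Lipschitz map $\Prob(G)\to X$.

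Assume moreover that $G$ is finitely generated of subexponential growth. Given a finite set $E\subset G$ and $\delta>0$, \cite[Proposition 2.2 and Remark 2.6]{KMST} provide a positive $\nu\in\Prob(G)$ with $|\nu(s^{-1}g)/\nu(g)-1|<\delta$ for all $s\in E$ and $g\in G$. The image of $\nu$ in $X$ is moved by at most $2D\delta$ by every element of $E$. The same weight and the same order are used in \cite{KMST} to produce diffeomorphisms close to the identity. Here only the bound $\|s\nu-\nu\|_1\le\delta$ matters, so the argument applies to every amenable left-orderable group.
\end{exmp}

\section{Synchronisation of orders}\label{s-shuffle}

The maps $A^g_a$ do not commute, so the point $\Phi_\nu(w)$ depends on $w$. To remove this dependence we will average over reorderings of $w$. The averaging must itself be carried out with the bicombings $[\cdot,\cdot]^g$, in some order, and we use $w$ for this purpose too.

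Let $F\subset G$ be finite, and let $w\in\Ord(F)$. We define the \emph{iterated midpoint} $M_w(f)\in X$ of a map $f\colon\{0,1\}^F\to X$ by induction on $|F|$. If $F$ is empty, then $M_w(f)$ is the unique value of $f$. Otherwise write $w=(g,v)$ with $v\in\Ord(F\setminus\{g\})$. For $i=0,1$, let $f_i\colon\{0,1\}^{F\setminus\{g\}}\to X$ be obtained from $f$ by giving the value $i$ to the coordinate $g$. We set
\[
M_w(f)=\big[M_v(f_0),M_v(f_1)\big]^g_{1/2}.
\]
Informally, we visit the elements of $F$ in the order $w$ and toss a coin at each of them. The next lemma says that two such visits can share their coins along any common subsequence.

\begin{lem}\label{l-coupling}
Suppose that $w\in\Ord(F)$ and $w'\in\Ord(F')$ agree on $C\subseteq F\cap F'$. Then for all $f\colon\{0,1\}^F\to X$ and $f'\colon\{0,1\}^{F'}\to X$ we have
\[
d(M_w(f),M_{w'}(f'))\le\E\,d(f(\alpha),f'(\alpha')),
\]
where $(\alpha,\alpha')$ is uniformly distributed among the pairs in $\{0,1\}^F\times\{0,1\}^{F'}$ such that $\alpha|_C=\alpha'|_C$.
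\end{lem}

\begin{proof}
We argue by induction on $|F|+|F'|$. There is nothing to prove when both sets are empty.

Suppose first that $w=(g,v)$ with $g\notin C$. By \eqref{e-convex} for the bicombing $[\cdot,\cdot]^g$,
\[
d(M_w(f),M_{w'}(f'))\le\frac12\sum_{i=0,1}d(M_v(f_i),M_{w'}(f')).
\]
The lists $v$ and $w'$ agree on $C$, and $\alpha(g)$ is a fair bit, independent of all other coordinates of $(\alpha,\alpha')$. So the induction hypothesis gives the result. The case where $w'$ begins with an element outside $C$ is symmetric.

In the remaining case, one of the lists begins with an element of $C$. Then $C$ is non-empty, so both lists are non-empty and both begin with an element of $C$. As they agree on $C$, we have $w=(g,v)$ and $w'=(g,v')$ with the same $g$. Now \ref{b2} applies, and gives
\[
d(M_w(f),M_{w'}(f'))\le\frac12\sum_{i=0,1}d(M_v(f_i),M_{v'}(f'_i)).
\]
The lists $v$ and $v'$ agree on $C\setminus\{g\}$, and $\alpha(g)=\alpha'(g)$ is a fair bit, independent of the other coordinates. We conclude again by induction.
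\end{proof}

We use the coins to shuffle the list. For $w\in\Ord(F)$ and $\alpha\in\{0,1\}^F$, let $w^\alpha\in\Ord(F)$ consist of the entries of $w$ on which $\alpha$ is $0$, followed by those on which $\alpha$ is $1$, each group keeping its order. To a map $\Phi\colon\Ord(F)\to X$ we associate the map $R\Phi\colon\Ord(F)\to X$ given by
\[
(R\Phi)(w)=M_w\big(\alpha\mapsto\Phi(w^\alpha)\big).
\]
For $h\in G$, define $h\Phi\colon\Ord(hF)\to X$ by $(h\Phi)(hw)=h\,\Phi(w)$. Shuffling commutes with relabelling the entries, so \eqref{e-family} and an induction on $|F|$ in the definition of $M_w$ give
\begin{equation}\label{e-R}
R(h\Phi)=h(R\Phi).
\end{equation}

The key point is that under repeated shuffling the set of shared coins never has to shrink, and always has a chance to grow.

\begin{prop}\label{p-sync}
Let $F,F'\subset G$ be finite, and consider maps $\Phi\colon\Ord(F)\to X$ and $\Phi'\colon\Ord(F')\to X$. Suppose that $d(\Phi(w),\Phi'(w'))\le\eta$ whenever $w$ and $w'$ agree on $F\cap F'$. Then
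\[
\limsup_{k\to\infty}\ \max_{w,w'}\ d\big((R^k\Phi)(w),(R^k\Phi')(w')\big)\le\eta,
\]
where the maximum is over \emph{all} pairs in $\Ord(F)\times\Ord(F')$.
\end{prop}

\begin{proof}
Let $m=|F\cap F'|$. For $0\le j\le m$, let $a_k(j)\in[0,D]$ be the maximum of $d((R^k\Phi)(w),(R^k\Phi')(w'))$ over the pairs which agree on some subset of $F\cap F'$ with $j$ elements. Set $\ell(j)=\limsup_k a_k(j)$. We have $a_0(m)\le\eta$, and we must show that $\ell(0)\le\eta$.

Suppose that $w$ and $w'$ agree on a set $C$ with $j$ elements, and let $(\alpha,\alpha')$ be as in Lemma \ref{l-coupling}. The lemma gives
\begin{equation}\label{e-rec}
d\big((R^{k+1}\Phi)(w),(R^{k+1}\Phi')(w')\big)\le\E\,d\big((R^k\Phi)(w^\alpha),(R^k\Phi')(w'^{\alpha'})\big).
\end{equation}
The order induced by $w^\alpha$ on $C$ depends only on $\alpha|_C$ and on the order induced by $w$ on $C$. Therefore $w^\alpha$ and $w'^{\alpha'}$ always agree on $C$. For $j=m$, this shows that $a_{k+1}(m)\le a_k(m)$, and hence $\ell(m)\le\eta$.

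If $j<m$, choose $g\in(F\cap F')\setminus C$. With probability $q=2^{-j-2}$, we have $\alpha=\alpha'=1$ on $C$ and $\alpha(g)=\alpha'(g)=0$. In that event $g$ precedes all elements of $C$ in both shuffled lists, so these agree on $C\cup\{g\}$. Thus \eqref{e-rec} yields
\[
a_{k+1}(j)\le(1-q)\,a_k(j)+q\,a_k(j+1).
\]
Passing to upper limits, we get $\ell(j)\le(1-q)\ell(j)+q\ell(j+1)$, that is, $\ell(j)\le\ell(j+1)$. Hence $\ell(0)\le\ell(m)\le\eta$.
\end{proof}

We can now extend Example \ref{e-orderable} to all groups.

\begin{thm}\label{t-precise}
Let $X$ be a complete metric space of finite diameter $D$ admitting a conical bicombing, and let $G$ be any group acting on $X$ by isometries. For every $o\in X$ there is a $G$-equivariant map $b\colon\Prob(G)\to X$ such that $b(\delta_g)=go$ for all $g\in G$, and
\[
d(b(\nu),b(\nu'))\le 2D\,\|\nu-\nu'\|_1\qquad\text{for all }\nu,\nu'\in\Prob(G).
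\]
\end{thm}

\begin{proof}
Fix $\nu\in\Prob_f(G)$, let $\Phi_\nu$ be given by Proposition \ref{p-order}, and let $I_k\subset X$ be the image of $R^k\Phi_\nu$. Proposition \ref{p-sync} with $\Phi=\Phi'=\Phi_\nu$ and $\eta=0$ shows that $\diam I_k\to0$. By \eqref{e-convex}, closed balls are stable under all the bicombings $[\cdot,\cdot]^g$. So a closed ball which contains $I_k$ contains $I_l$ for every $l\ge k$. Since $X$ is complete, the limit
\[
b(\nu):=\lim_{k\to\infty}(R^k\Phi_\nu)(w)
\]
exists and does not depend on $w\in\Ord(\supp\nu)$.

Proposition \ref{p-order}\ref{p-i} and \eqref{e-R} give $b(h\nu)=h\,b(\nu)$ and $b(\delta_g)=go$. By Proposition \ref{p-order}\ref{p-ii}, we can apply Proposition \ref{p-sync} to $\Phi_\nu$ and $\Phi_{\nu'}$ with $\eta=2D\|\nu-\nu'\|_1$. This proves the Lipschitz estimate on $\Prob_f(G)$, and $b$ extends to $\Prob(G)$ by continuity.
\end{proof}

Theorem \ref{t-main} is a special case of the following.

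\begin{cor}\label{c-precise}
Let $G$ be an amenable group acting by isometries on a metric space $X$ which admits a conical bicombing. If some orbit is bounded, then the action has almost fixed points.
\end{cor}

\begin{proof}
Let $Go$ be an orbit of finite diameter $r$. The set of $x\in X$ such that $d(x,go)\le r$ for all $g\in G$ contains $o$, is bounded and invariant, and is stable under the bicombing by \eqref{e-convex}. So we may assume that $X$ has finite diameter $D$. The action and the bicombing extend to the completion of $X$, and almost fixed points in the completion can be approximated by points of $X$. So we may also assume that $X$ is complete.

Let $E\subset G$ be finite and let $\delta>0$. By Reiter's characterisation of amenability (see \cite{Paterson}), there is $\nu\in\Prob(G)$ with $\|g\nu-\nu\|_1<\delta$ for all $g\in E$. The point $x=b(\nu)$ given by Theorem \ref{t-precise} satisfies $d(gx,x)=d(b(g\nu),b(\nu))\le2D\delta$ for all $g\in E$.
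\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
Theorem \ref{t-main} says that \eqref{i-1} implies \eqref{i-2}. Assume \eqref{i-2}, and let $G$ act on $K$ as in \eqref{i-3}. The set $K$ is bounded, and the action is isometric because both $g$ and $g^{-1}$ are nonexpansive. The norm is weak$^*$ lower semicontinuous, so the sets
\begin{equation}\label{e-closed}
\{x\in K:\|gx-x\|\le\varepsilon\}\qquad(g\in G,\ \varepsilon>0)
\end{equation}
are weak$^*$ closed. By \eqref{i-2}, any finitely many of them have a common point. By compactness they all have a common point, which is fixed by $G$. Finally, \eqref{i-3} applied to the set of means in $\ell^\infty(G)^*$ gives \eqref{i-1}.
\end{proof}

\section{On actions of semigroups}\label{s-semigroup}

The bicombings $[\cdot,\cdot]^g$ make no sense for non-invertible maps. We therefore replace the action of a semigroup by an isometric action of a group on an inverse limit. This space is no longer convex, but weak$^*$ compactness provides it with a conical bicombing.

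Recall that $S$ is \emph{left amenable} if there is a mean $m$ on $\ell^\infty(S)$ such that $m(t\mapsto f(st))=m(f)$ for all $f\in\ell^\infty(S)$ and $s\in S$. Every non-empty right ideal then has mean $1$, so any finitely many non-empty right ideals intersect. The first lemma collects standard consequences of this fact; compare \cite{Klawe,Paterson}.

\begin{lem}\label{l-ore}
Let $S$ be a left amenable semigroup satisfying \eqref{e-klawe}. There are an amenable group $G$ and a homomorphism $s\mapsto\bar s$ from $S$ to $G$ with the following property. For all finite sets $A\subset G$ and $B\subset S$, one can find $u\in G$ and elements $r_g\in S$, for $g\in A$, such that:
\begin{enumerate}[label=(\roman*)]
\item\label{o-i} $g\bar r_g=u$ for every $g\in A$;
\item\label{o-ii} $r_g=s\,r_{g\bar s}$ whenever $s\in B$ and both $g$ and $g\bar s$ belong to $A$.
\end{enumerate}
\end{lem}

\begin{proof}
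Write $a\sim b$ if the right ideal $\{t\in S:at=bt\}$ is non-empty. Since such ideals intersect, $\sim$ is an equivalence relation. It is clearly preserved by left multiplication. It is also preserved by right multiplication: if $at=bt$ and $c\in S$, we can choose $v$ with $cv\in tS$, and then $acv=bcv$. The quotient semigroup $\bar S$ is right cancellative by construction, and left cancellative by \eqref{e-klawe}. Any two of its principal right ideals intersect. By Ore's theorem, $\bar S$ embeds in a group $G$ such that $G=\bar S\bar S^{-1}$. Whenever $G$ acts by continuous affine maps on a non-empty compact convex set, Day's theorem gives a point fixed by $\bar S$, and hence by $G$. So $G$ is amenable.

If $g=\bar a\bar b^{-1}$, then $g\bar S$ contains $\bar a\bar S$. Hence the sets $g\bar S$, for $g\in A$, have a common element $u_0$. Choose $q_g\in S$ with $g\bar q_g=u_0$. For each of the finitely many pairs $(g,s)$ in \ref{o-ii}, the elements $q_g$ and $sq_{g\bar s}$ both map to $g^{-1}u_0$. So there is a single $t\in S$ such that $q_gt=sq_{g\bar s}t$ for all these pairs. We take $r_g=q_gt$ and $u=u_0\bar t$.
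\end{proof}

\begin{prop}\label{p-dilation}
Let $S$ and $K$ be as in Theorem \ref{t-semigroup}, and let $G$ be given by Lemma \ref{l-ore}. There are a non-empty bounded metric space $X$ with a conical bicombing, an isometric action of $G$ on $X$, and a nonexpansive map $\pi\colon X\to K$ such that $\pi(\bar sx)=s\,\pi(x)$ for all $s\in S$ and $x\in X$.
\end{prop}

\begin{proof}
Define
\[
X=\{x\in K^G: x_g=s\,x_{g\bar s}\text{ for all }g\in G,\ s\in S\},\qquad d(x,y)=\sup_{g\in G}\|x_g-y_g\|.
\]
This space is bounded, and $G$ acts on it isometrically by $(hx)_g=x_{h^{-1}g}$. The map $\pi(x)=x_1$ is nonexpansive, and $\pi(\bar sx)=x_{\bar s^{-1}}=s\,x_1$.

Let $\Lambda$ be the set of pairs $\lambda=(A,B)$ of finite subsets of $G$ and $S$, directed by inclusion. For each $\lambda$, choose $u^\lambda$ and $r^\lambda_g$ as in Lemma \ref{l-ore}. Fix an ultrafilter $\mathcal U$ on $\Lambda$ containing all the sets $\{\lambda:\lambda\ge\lambda_0\}$. For a family $z=(z^\lambda)\in K^\Lambda$, define $L(z)\in K^G$ by the weak$^*$ limits
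\[
L(z)_g=\lim_{\lambda\to\mathcal U}r^\lambda_g\,z^\lambda.
\]
By Lemma \ref{l-ore}\ref{o-ii} and the weak$^*$ continuity of each $s\in S$, we have $L(z)\in X$. In particular $X$ is non-empty. The maps $r_g^\lambda$ are nonexpansive and the norm is weak$^*$ lower semicontinuous, so
\begin{equation}\label{e-L}
d(L(z),L(z'))\le\sup_\lambda\|z^\lambda-z'^\lambda\|.
\end{equation}
For $x\in X$, put $J(x)=(x_{u^\lambda})_\lambda\in K^\Lambda$. By Lemma \ref{l-ore}\ref{o-i}, we have $r_g^\lambda x_{u^\lambda}=x_g$ as soon as $r_g^\lambda$ is defined, and so $L(J(x))=x$. Now set
\[
[x,y]_t=L\big((1-t)J(x)+tJ(y)\big).
\]
Then $[x,y]_0=x$ and $[x,y]_1=y$. The inequalities in \ref{b1} and \ref{b2} follow from \eqref{e-L}, because $\|x_{u^\lambda}-y_{u^\lambda}\|\le d(x,y)$ for all $x,y\in X$ and $\lambda\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-semigroup}]
By Corollary \ref{c-precise}, the action of $G$ on the space $X$ of Proposition \ref{p-dilation} has almost fixed points. We have $\|s\pi(x)-\pi(x)\|\le d(\bar sx,x)$. Hence the weak$^*$ closed sets \eqref{e-closed}, now indexed by elements of $S$, have the finite intersection property. This shows that $\Fix(S)$ is non-empty.

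For the retraction we follow an idea of Bruck \cite{Bruck}. Let $V^*$ be the dual space containing $K$, and let $\mathcal N$ be the set of nonexpansive maps $K\to K$ which fix $\Fix(S)$ pointwise. This is a bounded convex subset of $\ell^\infty(K,V^*)=\ell^1(K,V)^*$, and it contains the identity. On bounded sets, the weak$^*$ topology is that of pointwise weak$^*$ convergence. Thus $\mathcal N$ is weak$^*$ compact, and $S$ acts on it by the weak$^*$ continuous nonexpansive maps $f\mapsto s\circ f$. By the first part of the proof, this action has a fixed point. Such a fixed point takes its values in $\Fix(S)$, so it is the required retraction.
\end{proof}

\begin{rem}\label{r-klawe}
Condition \eqref{e-klawe} is obvious for left cancellative semigroups, and for commutative ones we can take $t=s$. If $S$ is finite and left amenable, each element of $S$ permutes the support of a left invariant mean, and any $t$ in this support works. In general, a left amenable semigroup satisfies \eqref{e-klawe} exactly when it satisfies the strong F{\o}lner condition, and Klawe gave examples where this fails; see \cite{Klawe,GK}. For such semigroups Lemma \ref{l-ore} is not available, and we do not know the answer to Lau's problem.
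\end{rem}

\begin{thebibliography}{99}

\bibitem{AD} D.~Aldous and P.~Diaconis, \emph{Shuffling cards and stopping times}, Amer. Math. Monthly \textbf{93} (1986), 333--348.

\bibitem{Basso} G.~Basso, \emph{Fixed point theorems for metric spaces with a conical geodesic bicombing}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 1642--1657.

\bibitem{Borzdynski} S.~Borzdy\'nski, \emph{Lau's fixed point problem for elementary amenable groups and finite left amenable semigroups}, arXiv:2611.19666 (2026).

\bibitem{BW} S.~Borzdy\'nski and A.~Wi\'snicki, \emph{A common fixed point theorem for a commuting family of weak$^*$ continuous nonexpansive mappings}, Studia Math. \textbf{225} (2014), 173--181.

\bibitem{Bruck} R.~E.~Bruck, \emph{A common fixed point theorem for a commuting family of nonexpansive mappings}, Pacific J. Math. \textbf{53} (1974), 59--71.

\bibitem{Chou} C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

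\bibitem{Day} M.~M.~Day, \emph{Fixed-point theorems for compact convex sets}, Illinois J. Math. \textbf{5} (1961), 585--590.

\bibitem{DeMarr} R.~DeMarr, \emph{Common fixed points for commuting contraction mappings}, Pacific J. Math. \textbf{13} (1963), 1139--1141.

\bibitem{DL} D.~Descombes and U.~Lang, \emph{Convex geodesic bicombings and hyperbolicity}, Geom. Dedicata \textbf{177} (2015), 367--384.

\bibitem{EH} A.~Es-Sahib and H.~Heinich, \emph{Barycentre canonique pour un espace m\'etrique \`a courbure n\'egative}, S\'eminaire de Probabilit\'es XXXIII, Lecture Notes in Math., vol.~1709, Springer, 1999, pp.~355--370.

\bibitem{GK} R.~D.~Gray and M.~Kambites, \emph{Amenability and geometry of semigroups}, Trans. Amer. Math. Soc. \textbf{369} (2017), 8087--8103.

\bibitem{KMST} S.-h.~Kim, N.~Matte Bon, M.~de la Salle, and M.~Triestino, \emph{Subexponential growth and $C^1$ actions on one-manifolds}, arXiv preprint, October 2024.

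\bibitem{Klawe} M.~Klawe, \emph{Semidirect product of semigroups in relation to amenability, cancellation properties, and strong F{\o}lner conditions}, Pacific J. Math. \textbf{73} (1977), 91--106.

\bibitem{Lau76} A.~T.-M.~Lau, \emph{Some fixed point theorems and their applications to $W^*$-algebras}, Fixed Point Theory and Its Applications (Halifax, 1975), Academic Press, 1976, pp.~121--129.

\bibitem{Lau91} A.~T.-M.~Lau, \emph{Amenability and fixed point property for semigroup of nonexpansive mappings}, Fixed Point Theory and Applications (Marseille, 1989), Pitman Res. Notes Math. Ser., vol.~252, Longman, 1991, pp.~303--313.

\bibitem{LT} A.~T.-M.~Lau and W.~Takahashi, \emph{Invariant means and fixed point properties for non-expansive representations of topological semigroups}, Topol. Methods Nonlinear Anal. \textbf{5} (1995), 39--57.

\bibitem{LZ} A.~T.-M.~Lau and Y.~Zhang, \emph{Fixed point properties for semigroups of nonlinear mappings and amenability}, J. Funct. Anal. \textbf{263} (2012), 2949--2977.

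\bibitem{MTT} N.~Monod, O.~Tamuz, and L.~Teryoshin, \emph{Groups with the fixed-point property}, arXiv:2610.18070 (2026).

\bibitem{Navas} A.~Navas, \emph{An $L^1$ ergodic theorem with values in a non-positively curved space via a canonical barycenter map}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 609--623.

\bibitem{Paterson} A.~L.~T.~Paterson, \emph{Amenability}, Math. Surveys Monogr., vol.~29, Amer. Math. Soc., 1988.

\bibitem{Takahashi} W.~Takahashi, \emph{Fixed point theorem for amenable semigroup of nonexpansive mappings}, K\=odai Math. Sem. Rep. \textbf{21} (1969), 383--386.

\bibitem{Wisnicki} A.~Wi\'snicki, \emph{Around the nonlinear Ryll-Nardzewski theorem}, Math. Ann. \textbf{377} (2020), 267--279.

\end{thebibliography}
\end{document}
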